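\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Vor}{\operatorname{Vor}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Crystallization in three dimensions]{Crystallization in three dimensions for screened Coulomb and steep Riesz gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently steep repulsive pair potential, the face-centered cubic lattice has the least energy among all point configurations of $\RR^3$ with the same density, and is the only periodic minimizer. This covers the screened Coulomb (Yukawa) and Gaussian potentials at all low densities, and the Riesz potential $r^{-s}$ at every density when $s$ is large. The result persists when a weak unscreened Coulomb interaction, with neutralizing background, is added. We also describe ground states at the microscopic scale: in any ball of radius $R$, all but $O(R^2)$ points have a nearly face-centered cubic environment, and points and energy are equidistributed. The main step is a Kepler inequality for slightly overlapping balls which is exact to first order in the overlaps. It is derived from the local inequality of Hales and Ferguson.
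\end{abstract}

\maketitle

\section{Introduction}

The crystallization conjecture asserts that identical particles with a reasonable pair interaction arrange themselves periodically at zero temperature, see \cite{BL,Le}. For point charges in the plane, Sandier and Serfaty \cite{SS} conjectured that the triangular lattice minimizes the Coulomb renormalized energy. As a step in that direction, Rota Nodari and Serfaty \cite{RNS}, following ideas of \cite{ACO}, showed that minimizers have equidistributed points and energy down to the microscopic scale. They asked for the same in higher dimensions, where it was obtained in \cite{PRN}.

Such results do not say which pattern the points form. The optimal pattern has since been identified in dimensions $8$ and $24$ \cite{CKMRV,PS}, and computer-assisted proofs of the planar conjecture have recently been announced \cite{OA,MS}. In these three dimensions a single lattice is optimal for all Gaussian interactions.

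Dimension three is different. One expects the body-centered cubic lattice for soft potentials, including the Coulomb one, and the face-centered cubic (fcc) lattice for steep ones. In particular fcc is the predicted ground state for strongly screened charges \cite{HFD}, for the Gaussian core model at low density \cite{St}, and for Riesz potentials with large exponent \cite{BL,Le}. The comparison among Bravais lattices is the subject of \cite{SaSt} and of the recent works \cite{LW1,LW2}.

Much less is known among arbitrary configurations. S\"ut\H{o} \cite{Su} found periodic ground states for oscillating potentials with nonnegative, compactly supported Fourier transform. The result closest to ours is that of Flatley and Theil \cite{FT}, who extended Theil's planar theorem \cite{Th}. They proved fcc crystallization for potentials with a narrow attractive well, supplemented by a three-body term. For Riesz potentials, the minimal energy is known to recover the best packing density in the limit $s\to\infty$ \cite{BHS}. This limit does not identify the minimizer for any finite $s$. Indeed there are uncountably many densest packings, and their relative energy differences are exponentially small in $s$.

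Here we prove that fcc is the exact ground state for every sufficiently steep repulsion. To our knowledge, this is the first crystallization theorem in dimension three for the Yukawa, Riesz or Gaussian interactions. The proof relies on the computer-assisted theorem of Hales and Ferguson \cite{H,HF}, including its equality case, and needs no further computation. The steepness threshold is universal but not explicit, and the pure Coulomb interaction is not covered.

\subsection{The energies: definitions}

We choose the unit of length so that the fcc lattice of the prescribed density is
\[
\Lambda=\sqrt2\,\{(a_1,a_2,a_3)\in\ZZ^3:\ a_1+a_2+a_3\text{ even}\}.
\]
Its volume per point is $v_0=4\sqrt2$, and its first three distances are $2$, $\sqrt8$ and $\sqrt{12}$. The twelve vectors of length $2$ form a cuboctahedron $K_c$, and there are six vectors of length $\sqrt8$.

\begin{defi}
A potential $\vp:(0,\infty)\to(0,\infty)$ is \emph{$s$-steep} if it is nonincreasing, tends to $0$ at infinity, is $C^1$ on $[1,\infty)$, and $r^s|\vp'(r)|$ is nonincreasing on $[1,\infty)$.
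\end{defi}

A \emph{periodic configuration} is a nonempty locally finite set $X\subset\RR^3$ which is invariant under some lattice $\Gamma$. We write $\TT=\RR^3/\Gamma$ and $N=\#(X/\Gamma)$. For periodic sets, \emph{all sums and cardinalities are taken per period}, that is, over $\Gamma$-orbits. The energy of a finite or periodic configuration for a potential $u$ is the sum over unordered pairs
\[
E_u(X)=\sum_{\{x,y\}\subset X}u(|x-y|).
\]
The energy per point, pressure and chemical potential of $\Lambda$ are
\[
\sigma(u)=\frac12\sum_{\xi\in\Lambda\setminus0}u(|\xi|),\quad
P(u)=-\frac1{6v_0}\sum_{\xi\in\Lambda\setminus0}|\xi|u'(|\xi|),\quad
\mu(u)=\sigma(u)+v_0P(u).
\]

\begin{defi}
Two distinct points of $X$ are \emph{neighbors} if their distance is at most $2.4$. If $x$ has exactly twelve neighbors, we set
\[
\tau(x)=\min\Big\{1,\ \min\max_{e\in K_c}|y_e-x-Re|\Big\},
\]
where the inner minimum is over $R\in O(3)$ and all labelings $(y_e)_{e\in K_c}$ of the neighbors. Otherwise $\tau(x)=1$. The \emph{defect} of $X$ is $D(X)=\sum_{x\in X}\tau(x)^2$.
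\end{defi}

\subsection{Main results on periodic configurations}

\begin{thm}\label{th1}
There are universal constants $s_0$ and $c_0>0$ such that, for every $s_0$-steep potential $\vp$ and every periodic configuration $X$,
\begin{equation}\label{main}
E_\vp(X)-N\sigma(\vp)+P(\vp)\big(|\TT|-v_0N\big)\ \ge\ c_0\,\vp(3.3)\,D(X).
\end{equation}
In particular, if $X$ has the density of $\Lambda$, then $E_\vp(X)\ge N\sigma(\vp)$, with equality if and only if $X$ is congruent to $\Lambda$.
\end{thm}

Neither the period lattice nor the number of points is restricted. The factor $\vp(3.3)$ is the price of a stacking fault, which creates pairs at distance $4\sqrt{2/3}\approx3.27$. Undoing the normalization, we get the following.

\begin{cor}
Let $\rho>0$ and $a=2^{1/6}\rho^{-1/3}$. Up to isometries, the fcc lattice is the unique minimizer of the energy per point among periodic configurations of density $\rho$, for each of the potentials
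\[
\frac{e^{-\kappa r}}r\quad(\kappa a\ge2s_0),\qquad r^{-s}\quad(s\ge s_0),\qquad e^{-\alpha r^2}\quad(\alpha a^2\ge2s_0+2).
\]
\end{cor}

We can also include long-range forces. Let $G$ be the mean zero solution of $-\Delta G=4\pi(\delta_0-|\TT|^{-1})$ on $\TT$. Up to normalization, the Coulomb renormalized energy \cite{RS} of $X/\Gamma=\{x_1,\dots,x_N\}$ is
\[
W(X)=\frac12\sum_{i\ne j}G(x_i-x_j)+\frac N2\lim_{x\to0}\Big(G(x)-\frac1{|x|}\Big).
\]

\begin{thm}\label{th2}
There is a universal $q_0>0$ with the following property. If $\vp$ is $s_0$-steep and $0\le q\le q_0\vp(3.3)$, then $\Lambda$ is, up to isometries, the unique minimizer of $(E_\vp+qW)/N$ among periodic configurations of density $1/v_0$.
\end{thm}

\subsection{Main results on finite systems and ground states}

In this subsection $\vp$ is $s_0$-steep, and $\sigma,P,\mu$ refer to $\vp$.

\begin{thm}\label{th3}
Let $\Omega$ be the closure of a bounded Lipschitz domain. There is $C=C(\vp,\Omega)$ such that for every $L\ge1$ and every finite $X\subset L\Omega$,
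\begin{equation}\label{cont}
E_\vp(X)-\mu\,\#X+P|L\Omega|\ \ge\ c_0\vp(3.3)D(X)-CL^2.
\end{equation}
If $|L\Omega|=v_0N$ and $N\to\infty$, the infimum of the energy of $N$ points in $L\Omega$ is $N\sigma+O(N^{2/3})$, and every minimizer has $D(X)=O(N^{2/3})$.
\end{thm}

Applying \eqref{cont} to balls $B_L$ shows that $\Lambda$ is optimal among all configurations, periodic or not. If $\#(X\cap B_L)/|B_L|\to1/v_0$, then
\[
\liminf_{L\to\infty}\frac{E_\vp(X\cap B_L)}{\#(X\cap B_L)}\ge\sigma.
\]
Theorem \ref{th3} also evaluates the constant $C_{s,3}$ of Hardin and Saff \cite{HS}, which is the limit of $N^{-1-s/3}\min\sum_{i\ne j}|x_i-x_j|^{-s}$ for $N$ points in the unit cube:
\[
C_{s,3}=v_0^{s/3}\sum_{\xi\in\Lambda\setminus0}|\xi|^{-s}\qquad\text{for all }s\ge s_0.
\]

Our last result holds around any point, as do those of \cite{RNS}. A uniformly discrete subset $X$ of a set $U\subset\RR^3$ is a \emph{ground state in $U$} if removing finitely many points and adding finitely many points of $U$ never decreases $E_\vp-\mu\,\#$. The change in this quantity is an absolutely convergent sum, even if $X$ is infinite.

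\begin{thm}\label{th4}
There is $C=C(\vp)$ such that if $X$ is a ground state in $U$ and $B\subset U$ is any ball of radius $R\ge1$, then
\[
\sum_{x\in X\cap B}\tau(x)^2\le CR^2,\qquad
\Big|\#(X\cap B)-\frac{|B|}{v_0}\Big|+\Big|E_\vp(X\cap B)-\sigma\frac{|B|}{v_0}\Big|\le CR^{5/2}.
\]
\end{thm}

\subsection{Open questions and plan of the paper}

The following questions remain open.
\begin{itemize}
\item An explicit value of $s_0$ would require a quantitative form of the equality case in \cite{H}. The conjectured range for Riesz potentials, $s>3/2$, is beyond the present method, and so is the body-centered cubic phase.
\item We do not know whether $R^{5/2}$ can be replaced by $R^2$ in Theorem \ref{th4}.
\item We prove nothing about long-range order at positive temperature.
\end{itemize}

The proof separates three energy scales. A point whose environment is far from every close packing wastes volume, and costs an amount of order $P$. Elastic distortions are controlled by the convexity of the interaction between neighbors. Stacking faults cost only $\vp(3.3)$. The difficulty is that no error proportional to $N$ can be afforded at any stage.

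Section \ref{sec2} contains the volume inequality. We apply the theorem of Hales and Ferguson only near the defects, and compute the volume directly elsewhere. The boundary between the two regions is selected by a pigeonhole argument, in the spirit of the good boundaries of \cite{ACO,RNS}. In Section \ref{sec3} we express the interaction of distant pairs through the distances between neighbors. The idea of such a resummation is due to Theil \cite{Th}, see also \cite{FT}. We carry it out with Euler's quadrilateral identity. Section \ref{sec4} proves Theorems \ref{th1} and \ref{th2}, and Section \ref{sec5} proves Theorems \ref{th3} and \ref{th4}. The appendix explains how the statement we use is read from \cite{H}.

Until the end of Section \ref{sec4}, the constants $c,C>0$ and those in $O(\cdot)$ are universal. Passing to a sublattice of $\Gamma$ multiplies all sums by the same factor. We therefore assume that $\Gamma$ has no nonzero vector shorter than $100$.

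\section{A Kepler inequality for overlapping balls}\label{sec2}

A \emph{packing} is a set with mutual distances at least $2$. A \emph{close packing} is a stack of triangular layers of side $2$, at spacing $2\sqrt{2/3}$, each lying over holes of the previous one. We use the following classical facts, see \cite[Chapter 1]{DSP}.

In a close packing, the twelve neighbors of a point form a copy of $K_c$ or of the twisted cuboctahedron $K_h$. The latter contains pairs at distance $4\sqrt{2/3}$. All other points are at distance at least $\sqrt8$. Conversely, a nonempty packing in which every point is surrounded by $K_c$ or $K_h$ is a close packing, and it is congruent to $\Lambda$ if only $K_c$ occurs. A close packing has covering radius $\sqrt2$. It is the vertex set of a face-to-face tiling by regular tetrahedra of volume $2\sqrt2/3$ and regular octahedra of volume $8\sqrt2/3$. Eight tetrahedra and six octahedra meet at each vertex, and two of each kind along each edge.

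A pair of neighbors $b=\{x,y\}$ of $X$ is called a \emph{bond}, and we set $t_b=|x-y|-2$. Let $\ep\le1/100$ be a universal constant, fixed after Lemma \ref{cells}. A point $x\in X$ is \emph{regular} if there is a close packing $\mathcal P$ such that every point of $X\cap B(x,20)$ is within $\ep$ of $\mathcal P$, and every point of $\mathcal P\cap B(x,20)$ is within $\ep$ of $X$. Otherwise $x$ is \emph{singular}. We denote by $S$ the number of singular points.

\begin{prop}\label{kepler}
There are universal constants $\eta_0\in(0,\ep]$ and $c_1,C_0>0$ with the following property. If $0<\eta\le\eta_0$ and $X$ is a periodic configuration with mutual distances at least $2-\eta$, then
\begin{equation}\label{softkepler}
|\TT|-v_0N\ \ge\ \sum_b\big(\sqrt2\,\bar t_b-C_0\bar t_b^{\,2}\big)+c_1S,\qquad\bar t_b=\min(t_b,\eta).
\end{equation}
\end{prop}

The coefficient $\sqrt2$ is the only possible one, as dilations of $\Lambda$ show.

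\subsection{Preliminary results}

A packing is \emph{saturated} if no point can be added to it. We write $\Vor(v)$ for the Voronoi region of a point $v$.

\begin{prop}[Hales and Ferguson \cite{H,HF}]\label{hales}
Let $V$ be a saturated packing. There is a family $\mathcal Q$ of tetrahedra with vertices in $V$, each having five edges of length at most $2.51$ and a sixth of length at most $\sqrt8$, and there are numbers $A(\Delta,v)$, for $\Delta\in\mathcal Q$ and $v$ a vertex of $\Delta$, with the following properties.
\begin{enumerate}
\item[(i)] $|A(\Delta,v)|\le C$ and $\sum_{v\in\Delta}A(\Delta,v)=0$.
\item[(ii)] $\delta(v):=|\Vor(v)|+\sum_{\Delta\ni v}A(\Delta,v)-v_0\ge0$ for every $v\in V$.
\item[(iii)] For every $\theta>0$ there is $\delta_\theta>0$, independent of $V$, such that if $\delta(v)\le\delta_\theta$, then exactly twelve other points of $V$ lie within distance $2.5$ of $v$, and they are within $\theta$ of a copy of $K_c$ or $K_h$ centered at $v$.
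\item[(iv)] If the edge lengths of $\Delta$ are within $\theta$ of $(2,2,2,2,2,2)$ or of $(2,2,2,2,2,\sqrt8)$, then $|A(\Delta,v)|\le C\theta$.
\end{enumerate}
\end{prop}

Let $X$ be as in Proposition \ref{kepler}. We add $\Gamma$-orbits to $X$ for as long as the mutual distances can be kept at least $2-\eta$, and call the result $Y$. The added points are called \emph{ghosts}. From now on Voronoi regions are those of $Y$. With $\lambda=2/(2-\eta)$, the set $\lambda Y$ is a saturated packing. We write $\delta(y)$ for the quantity in (ii) at the point $\lambda y$.

A \emph{cell} is a set of four or six points of $X$, at least one of them regular, whose bonds form the edge graph of a tetrahedron or of an octahedron. We identify a cell $Z$ with its convex hull and set $t(Z)=\sum_{b\subset Z}|t_b|$.

\begin{lem}\label{cells}
The following holds for all small enough $\ep$ and $\eta$, with constants independent of both.
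\begin{enumerate}
\item[(a)] A regular point has twelve neighbors and is a vertex of eight tetrahedral and six octahedral cells, which do not overlap. Each of its bonds lies in two cells of each kind.
\item[(b)] The Voronoi region of a regular point is covered by the cells containing that point. Every cell is covered by the Voronoi regions of its own vertices.
\item[(c)] A cell $Z$ with $k$ vertices is within $Ct(Z)$ of a regular polyhedron $Z_0$ with edges of length $2$. With $a_4=\sqrt2/6$ and $a_6=\sqrt2/3$, we have
\begin{gather}
\Big||Z|-|Z_0|-a_k\sum_{b\subset Z}t_b\Big|\le\frac{C_0}4\sum_{b\subset Z}t_b^2,\label{vol1}\\
|Z\cap\Vor(z)|=|Z_0|/k+O(t(Z))\quad\text{for each vertex $z$ of $Z$}.\label{vol2}
\end{gather}
\end{enumerate}
\end{lem}

\begin{proof}
Near a regular point $x$, the bonds correspond to the edges of the tiling of $\mathcal P$, and the cells to its tiles. The tiles have triangular faces, so they still form a tiling after their vertices are moved by $\ep$. This gives (a).

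There is no ghost in $B(x,15)$, because $\sqrt2+\ep<2-\eta$. In the tiling of $\mathcal P$, a boundary point of the union of the tiles around a vertex $z$ lies on a face not containing $z$. It is therefore at distance at least $\sqrt2$ from $z$, and at most $2/\sqrt3$ from another vertex. This strict inequality survives the perturbation. Hence, for $z\in X\cap B(x,10)$, the region $\Vor(z)$ is interior to the union of the displaced tiles around $z$. This gives (b).

The regular tetrahedron and octahedron are infinitesimally rigid and have $3k-6$ edges. The edge lengths are thus smooth local coordinates on their shapes, which gives the first assertion of (c). The volume is a smooth function of these coordinates, homogeneous of degree $3$. By symmetry its partial derivatives at $Z_0$ are all equal, so they equal $3|Z_0|/(2(3k-6))=a_k$. This proves \eqref{vol1} and defines $C_0$. Finally, by (b), $Z\cap\Vor(z)$ is the part of $Z$ which is closer to $z$ than to the other vertices. Its volume is a Lipschitz function of the vertices, and equals $|Z_0|/k$ at $Z_0$.
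\end{proof}

We set $\ell(t)=\sqrt2\,t-C_0t^2$. We now fix $\ep$ so that the lemma applies and $\ell'\ge1$ on $[-2\ep,2\ep]$.

\begin{lem}\label{witness}
There are universal constants $R_0\ge1$ and $\delta_0>0$ such that, for $\eta$ small enough, every singular point is within distance $R_0$ of a ghost or of a point $y\in Y$ with $\delta(y)\ge\delta_0$.
\end{lem}

\begin{proof}
Otherwise there are $\eta_n\to0$ and sets $X_n\subset Y_n$ such that $0$ is a singular point of $X_n$, while $B(0,n)$ contains no ghost and only points with $\delta\le1/n$. A subsequence of $X_n$ converges locally to a packing containing $0$. By Proposition \ref{hales}(iii), every point of the limit is surrounded by $K_c$ or $K_h$. The limit is thus a close packing. Then $0$ is regular for large $n$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{kepler}}

Let $\Sigma$ be the set of singular points and ghosts, and $d(y)=\dist(y,\Sigma)$. For an integer $k\ge1$, set $\rho_k=R_0+8k$ and
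\[
Y^-=\{y\in Y:d(y)\le\rho_k\},\qquad Y^+=Y\setminus Y^-,
\]
\[
L_k=\{y\in Y:\rho_k-4<d(y)\le\rho_k+4\},\qquad G_k=\sum_{x\in L_k}\sum_{b\ni x}(t_b-\eta)_+.
\]
The points of $Y^+\cup L_k$ are regular points of $X$, and $\#(Y^-\cup L_k)\le C\rho_k^3\#\Sigma$.

We say that a cell or a tetrahedron is \emph{cut} if it has vertices in both $Y^-$ and $Y^+$. Cells have diameter less than $3$, so a cut cell has all its vertices in $L_k$. Since $t_b\ge-\eta$, we have $|t_b|\le\eta+(t_b-\eta)_+$. Therefore
\begin{equation}\label{cut}
\sum_{Z\text{ cut}}\big(t(Z)+\eta\big)\le C\mathcal E_k,\qquad\text{where }\mathcal E_k=G_k+\eta\rho_k^3\#\Sigma.
\end{equation}

\noindent\textbf{Step 1.} We bound the volume near $\Sigma$.
Consider a tetrahedron $\Delta$ of the family $\mathcal Q$ of $\lambda Y$ such that $\lambda^{-1}\Delta$ is cut. The vertices of $\lambda^{-1}\Delta$ are in $L_k$, hence regular. They correspond to four points of a close packing with five distances equal to $2$ and the sixth equal to $2$ or $\sqrt8$. Inspection of $K_c$ and $K_h$ shows that such points span a tetrahedral tile or a quarter of an octahedral tile. So $\lambda^{-1}\Delta$ is spanned by vertices of a cut cell $Z$. By Lemma \ref{cells}(c) and Proposition \ref{hales}(iv),
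\[
|A(\Delta,\cdot)|\le C(t(Z)+\eta).
\]

We now sum the identity defining $\delta$ over the points of $Y^-$ in a large ball, divide by the number of periods in the ball, and let its radius tend to infinity. By (i), only cut tetrahedra contribute in the limit, and their contribution is bounded by \eqref{cut}. Each ghost contributes at least $v_0$. Each point provided by Lemma \ref{witness} lies in $Y^-$ and serves at most $CR_0^3$ singular points. Since $\lambda^3=1+O(\eta)$, we obtain
\begin{equation}\label{inside}
\sum_{y\in Y^-}|\Vor(y)|\ge v_0\#(X\cap Y^-)+4c_1\#\Sigma-C\mathcal E_k,
\end{equation}
with $c_1>0$ and $C$ independent of $k$ and $\eta$.

\smallskip\noindent\textbf{Step 2.} We bound the remaining volume.
By Lemma \ref{cells}(b), it is the sum of $|Z\cap\Vor(x)|$ over all cells $Z$ and all their vertices $x\in Y^+$. For a cell with $j$ vertices, set
\[
m(Z,x)=\frac{|Z_0|}j+\frac12\sum_{x\in b\subset Z}\Big(a_jt_b-\frac{C_0}4t_b^2\Big).
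\]
A cell with all its vertices in $Y^+$ contributes $|Z|$, which is at least $\sum_xm(Z,x)$ by \eqref{vol1}. For a cut cell, \eqref{vol2} gives $|Z\cap\Vor(x)|\ge m(Z,x)-Ct(Z)$. By Lemma \ref{cells}(a) and $2a_4+2a_6=\sqrt2$, a regular point satisfies
\[
\sum_{Z\ni x}m(Z,x)=v_0+\frac12\sum_{b\ni x}\ell(t_b).
\]
Its bonds have $|t_b|\le2\ep$, so that $\ell(t_b)\ge\ell(\bar t_b)+(t_b-\eta)_+$. Moreover $L_j\subset Y^+$ for $j>k$. Finally, $|\ell(\bar t_b)|\le C\eta$ for every bond, so the bonds meeting $Y^-$ can be included at a cost $C\mathcal E_k$. Hence
\begin{equation}\label{outside}
\sum_{x\in Y^+}|\Vor(x)|\ge v_0\#Y^++\sum_b\ell(\bar t_b)+\frac12\sum_{j>k}G_j-C\mathcal E_k.
\end{equation}
If $\Sigma$ is empty, this already proves the proposition. We assume from now on that it is not.

\smallskip\noindent\textbf{Step 3.} We choose $k$.
Let $\Phi_k=c_1\#\Sigma+\frac12\sum_{j\ge k}G_j$. Adding \eqref{inside} and \eqref{outside} gives, for a universal $C_1$,
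\begin{equation}\label{total}
|\TT|-v_0N-\sum_b\ell(\bar t_b)\ge(3c_1-C_1\eta\rho_k^3)\#\Sigma+\Phi_{k+1}-C_1G_k.
\end{equation}
Suppose that $C_1G_k>\Phi_{k+1}$ for $k=1,\dots,K$. Then $\Phi_2<C_1G_1\le C\#\Sigma$, and
\[
\Phi_k=\Phi_{k+1}+\tfrac12G_k\ge\Big(1+\frac1{2C_1}\Big)\Phi_{k+1}\qquad(2\le k\le K).
\]
Since $\Phi_{K+1}\ge c_1\#\Sigma$, this is impossible for a large universal $K$. There is thus $k\le K$ with $C_1G_k\le\Phi_{k+1}$. Taking $\eta_0\le c_1/(C_1\rho_K^3)$, we deduce \eqref{softkepler} from \eqref{total}.\qed

\section{Comparison of long and short distances}\label{sec3}

In this section $X$ is periodic, with mutual distances at least $1.9$. We write $D=D(X)$ and
\[
T=\sum_b\Big(t_b+\frac{t_b^2}4\Big)=\frac14\sum_{b=\{x,y\}}\big(|x-y|^2-4\big).
\]
For a potential $w:(0,\infty)\to\RR$ which is $C^2$ on $[1,\infty)$, with negative part $w_-$, let
\[
\|w\|=\sup_{r<1}w_-(r)+\sup_{r\ge1}r^{20}\big(|w|+|w'|+|w''|\big)(r).
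\]
Denoting by $\sum'$ the sum over $\xi\in\Lambda$ with $|\xi|\ge\sqrt{12}$, we also set
\[
\sigma_3=\frac12{\sum}'\vp(|\xi|),\quad p_3=\frac1{24}{\sum}'|\xi||\vp'(|\xi|)|,\quad
\Theta={\sum}'|\xi|^{10}\big(\vp+|\vp'|\big)(|\xi|).
\]

\begin{prop}\label{far}
If $\vp$ is $20$-steep and $\|w\|<\infty$, then
\begin{gather}
\sum_{\{x,y\}:\,|x-y|>3.3}\vp(|x-y|)\ge N\sigma_3-p_3T-C\Theta D,\label{far1}\\
\big|E_w(X)-N\sigma(w)+\sqrt2P(w)T\big|\le C\|w\|D.\label{far2}
\end{gather}
\end{prop}

\subsection{Preliminary results}

Let $O_h$ be the symmetry group of $K_c$, which has $48$ elements and preserves $\Lambda$. For each $x$ with $\tau(x)\le1/100$ we choose, periodically, a matrix $R_x$ realizing $\tau(x)$. The \emph{frames} at $x$ are the $48$ pairs $\omega=(x,R_xg)$, $g\in O_h$.

For $r\ge2$, let $m_r(x)=\max\{\tau(y):|y-x|\le3r\}$. We say that $x$, and each of its frames, is \emph{$r$-flat} if $m_r(x)\le c_2r^{-2}$, where $c_2\le1/100$ is a small universal constant. An $r$-flat point is $r'$-flat for $2\le r'\le r$. If $N_r$ is the number of points which are not $r$-flat, then
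\begin{equation}\label{nonflat}
\sum_xm_r(x)^2\le Cr^3D,\qquad N_r\le Cr^7D.
\end{equation}

\begin{lem}\label{chart}
Let $\omega=(x,R)$ be $r$-flat and let $\xi\in\Lambda$, $|\xi|\le r$. There is a unique frame $\omega+\xi=(y_\omega(\xi),R')$ such that
\begin{equation}\label{chartest}
|y_\omega(\xi)-x-R\xi|\le\frac1{10},\qquad\|R'-R\|\le\frac1{10r}.
\end{equation}
It satisfies $|y_\omega(\xi)-x-R\xi|\le Cr^2m_r(x)$. The map $\omega\mapsto\omega+\xi$ is injective on $r$-flat frames and commutes with $\Gamma$.
\end{lem}

\begin{proof}
We first make one step. Let $(x,R)$ be a frame, $e\in K_c$, and $y$ the corresponding neighbor. Suppose that $\tau(x)$ and $\tau(y)$ are at most a small number $m$. Complete $0,e$ to a regular tetrahedron $0,e,e',e''$ of $\Lambda$. Then $y$ has neighbors within $2m$ of $y-Re$, $y+R(e'-e)$ and $y+R(e''-e)$. Under $R_y$ they correspond to the vertices of a triangular face of $K_c$. The group $O_h$ is transitive on ordered triangular faces, and the vertices of such a face form a basis. So $y$ has a frame within $Cm$ of $R$.

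Up to a permutation of coordinates, $\xi=\sqrt2(a_1,a_2,a_3)$ with $a_3$ and $a_1+a_2$ even. Then
\begin{equation}\label{decomp}
\frac\xi{\sqrt2}=\frac{a_1+a_2}2(1,1,0)+\frac{a_1-a_2}2(1,-1,0)+\frac{a_3}2\big[(1,0,1)+(-1,0,1)\big].
\end{equation}
Thus $\xi$ is a sum of $\max(|a_1|,|a_2|)+|a_3|\le r$ vectors of $K_c$. Iterating the step above, we stay in $B(x,3r)$. We accumulate an error $Crm_r(x)$ on the matrix and $Cr^2m_r(x)$ on the position. This gives \eqref{chartest} if $c_2$ is small. Uniqueness and injectivity follow from \eqref{chartest}, since distinct points are at least $1.9$ apart and distinct elements of $O_h$ are at least $1$ apart.
\end{proof}

For any frame $\omega=(x,R)$ and $\xi\in\Lambda$, let $q_\omega(\xi)=|y-x|^2-|\xi|^2$ if there is $y\in X$ within $1/2$ of $x+R\xi$, and $q_\omega(\xi)=0$ otherwise. Note that $|q_\omega(\xi)|\le2|\xi|$. Each $q_\omega(\xi)$ is of first order in the distortion. The next lemma identifies their sum up to an error of second order.

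\begin{lem}\label{euler}
For $\xi\in\Lambda\setminus0$ and $r=|\xi|$,
\[
\frac1{48}\sum_{\omega\ r\text{-flat}}q_\omega(\xi)=\frac{r^2}6T+O(r^{10}D),\qquad\sum_{\omega\ r\text{-flat}}q_\omega(\xi)^2\le Cr^9D.
\]
\end{lem}

\begin{proof}
The second estimate follows from $|q_\omega(\xi)|\le Cr^3m_r(x)$ and \eqref{nonflat}.

For the first one, let $Q(\zeta)=\sum_\omega q_\omega(\zeta)$, where the sum is over all frames. This function is invariant under $O_h$. If $|\alpha|,|\zeta|\le r$, the injectivity in Lemma \ref{chart} and \eqref{nonflat} give
\begin{equation}\label{shift}
\sum_{\omega\ r\text{-flat}}q_{\omega+\alpha}(\zeta)=Q(\zeta)+O(rN_r)=Q(\zeta)+O(r^8D).
\end{equation}
If also $|\alpha+\zeta|\le r$, then \eqref{chartest} shows that, for $r$-flat $\omega$,
\[
q_{\omega+\alpha}(\zeta)=|y_\omega(\alpha+\zeta)-y_\omega(\alpha)|^2-|\zeta|^2.
\]

Euler's identity for four points, with $z_5=z_1$, reads
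\[
|z_1-z_3|^2+|z_2-z_4|^2=\sum_{i=1}^4|z_i-z_{i+1}|^2-|z_1-z_2+z_3-z_4|^2.
\]
Let $\alpha,\beta\in\Lambda$ be such that $|\alpha+\beta|\le r$ and $\alpha-\beta$ is in the $O_h$-orbit of $\alpha+\beta$. We apply the identity to the images under $y_\omega$ of $0,\alpha,\alpha+\beta,\beta$. The last term is $O(r^4m_r(x)^2)$. Summing over $r$-flat frames and using \eqref{shift} and $Q(\alpha-\beta)=Q(\alpha+\beta)$, we find
\begin{equation}\label{pyth}
Q(\alpha+\beta)=Q(\alpha)+Q(\beta)+O(r^8D).
\end{equation}
Next, let $k\ge1$ and $0<|k\alpha|\le r$. We apply the identity
\[
\Big|\sum_{j=1}^kd_j\Big|^2=k\sum_{j=1}^k|d_j|^2-\sum_{i<j}|d_i-d_j|^2
\]
to $d_j=y_\omega(j\alpha)-y_\omega((j-1)\alpha)$. In the same way, this gives
\begin{equation}\label{mult}
Q(k\alpha)=k^2Q(\alpha)+O(k^2r^8D).
\end{equation}

We now follow the decomposition \eqref{decomp}. Relation \eqref{pyth} separates the third term from the first two, by the reflection of the third coordinate. It separates the first two terms from each other, by the exchange of the first two coordinates. It also separates the two vectors in the bracket, since $(0,0,2)$ and $(2,0,0)$ are in the same orbit. Together with \eqref{mult}, this yields, for $e\in K_c$,
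\[
Q(\xi)=\frac{r^2}4Q(e)+O(r^{10}D).
\]
Each neighbor of a point with frames corresponds to $e$ in exactly four of these frames, and at most $CD$ points have no frames. Hence $Q(e)=32T+O(D)$. We conclude by \eqref{shift} with $\alpha=0$.
\end{proof}

\subsection{Proof of Proposition \ref{far}}

Fix a frame $\omega$ at $x$. The points $y_\omega(\xi)$, where $\xi\ne0$ ranges over the vectors such that $x$ is $|\xi|$-flat, are distinct. We call them \emph{matched}. If $|\xi|\ge\sqrt{12}$, then $|y_\omega(\xi)-x|\ge\sqrt{12}-0.1>3.3$.

The function $F(a)=\vp(\sqrt a)$ is convex on $[1,\infty)$, so
\[
\vp(|y_\omega(\xi)-x|)\ge\vp(|\xi|)+\frac{\vp'(|\xi|)}{2|\xi|}q_\omega(\xi).
\]
We discard all other pairs, which is allowed since $\vp\ge0$, average over the frames at $x$, and sum over $x$. By Lemma \ref{euler}, the left-hand side of \eqref{far1} is at least
\[
\frac12{\sum}'\Big[(N-N_{|\xi|})\vp(|\xi|)+\frac{\vp'(|\xi|)}{2|\xi|}\Big(\frac{|\xi|^2}6T+O(|\xi|^{10}D)\Big)\Big].
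\]
With \eqref{nonflat}, this is \eqref{far1}.

For \eqref{far2} we make the same computation with all $\xi\neq0$, noting that $\sqrt2P(w)=-\frac1{24}\sum|\xi|w'(|\xi|)$. Convexity is replaced by Taylor's formula. By the second estimate of Lemma \ref{euler}, the remainders add up to $O(\|w\|D)$.

It remains to bound the unmatched pairs. Suppose that $y\ne x$ and that $x$ is $(|y-x|+2)$-flat. Choose $\xi\in\Lambda$ with $|y-x-R\xi|\le\sqrt2$. Then $|y-y_\omega(\xi)|<1.9$, so $y=y_\omega(\xi)$ is matched. The unmatched pairs, including those for which $x$ has no frames, therefore contribute at most
\[
C\|w\|\sum_{n\ge2}n^{2}n^{-20}N_{n+2}\le C\|w\|D.
\]
This proves \eqref{far2}.\qed

\section{Proof of Theorem \ref{th1} and Theorem \ref{th2}}\label{sec4}

Both theorems follow from the next statement.

\begin{prop}\label{general}
There are universal $s_0\ge20$ and $c_0\in(0,1]$ such that the following holds. If $\vp$ is $s_0$-steep, $\|w\|\le c_0\vp(3.3)$ and $u=\vp+w$, then every periodic configuration satisfies
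\[
\mathcal G(X):=E_u(X)-\mu(u)N+P(u)|\TT|\ge c_0\vp(3.3)D(X).
\]
\end{prop}

\subsection{Proof of Proposition \ref{general}}

We fix $\eta=\min\{\eta_0,1/(4C_0+8)\}$. Let $\vp$ be $s$-steep and $\|w\|\le\vp(3.3)$. The notation $o(\cdot)$ refers to $s\to\infty$ and is uniform in $\vp$ and $w$.

\smallskip\noindent\textbf{Step 1.} We compare the energy scales.
Let $p_1=|\vp'(2)|$, $p_2=|\vp'(\sqrt8)|/\sqrt2$ and
\[
p=\sqrt2P(u)=p_1+p_2+p_3+\sqrt2P(w).
\]
For $r'\ge r\ge1$, steepness gives $|\vp'(r')|\le(r/r')^s|\vp'(r)|$. By integration, $\vp(r)\le r|\vp'(r)|/(s-1)$. It follows that
\begin{equation}\label{scales}
\sigma(\vp)+p_2+p_3+\|w\|=o(p_1),\qquad p=p_1+o(p_1),\qquad\mu(u)=O(p_1).
\end{equation}
We also have $\vp(3.3)\ge|\vp'(3.4)|/10$ and $\vp(2-\eta)\ge\frac\eta2|\vp'(2-\frac\eta2)|$. Since $3.4<\sqrt{12}$, we deduce
\begin{equation}\label{scales2}
\Theta=o(\vp(3.3)),\qquad p_1=o(\vp(2-\eta)).
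\end{equation}

\smallskip\noindent\textbf{Step 2.} We reduce to separated configurations.
Suppose that two points of $X$ are at distance less than $2-\eta$. Let $n$ be the largest number of points in a closed ball of radius $1/2$. Every $x\in X$ satisfies $\sum_yw_-(|x-y|)\le Cn\|w\|$, the sum being over all other points. If $n\ge2$, pick $x$ in a ball containing $n$ points. Otherwise pick $x$ in a pair at distance less than $2-\eta$. In both cases at least $n/2$ points from other orbits lie within distance $2-\eta$ of $x$. For large $s$, deleting the orbit of $x$ therefore lowers $\mathcal G$ by at least
\[
\frac n2\vp(2-\eta)-Cn\|w\|-\mu(u)\ge p_1.
\]
After some number $M$ of such deletions we reach a configuration $X'$ with mutual distances at least $2-\eta$, and $\mathcal G(X)\ge\mathcal G(X')+Mp_1$. A deleted point has a bounded number of neighbors in $X'$, so $D(X)\le D(X')+CM$. As $\vp(3.3)=o(p_1)$, it suffices to treat $X'$, which we rename $X$.

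\smallskip\noindent\textbf{Step 3.} We bound the pairs at distance at most $3.3$.
By Lemma \ref{cells}(a) there are $6N+O(S)$ bonds. Their $\vp$-energy is at least
\begin{equation}\label{first}
6N\vp(2)+\sum_b\big(\vp(2+t_b)-\vp(2)\big)-o(p_1)S.
\end{equation}

Next, let $d_1,d_2,d_3$ be the lengths of the diagonals of an octahedral cell $Z$. Euler's identity for its three equatorial quadrilaterals gives $2\sum_id_i^2\le\sum_{b\subset Z}(2+t_b)^2$. Since $F(a)=\vp(\sqrt a)$ is convex and $4F'(8)=-p_2$,
\[
\sum_i\vp(d_i)\ge3\vp(\sqrt8)-\frac{p_2}2\sum_{b\subset Z}\Big(t_b+\frac{t_b^2}4\Big).
\]
There are $N+O(S)$ octahedral cells, and they have distinct diagonals. All but $O(S)$ bonds lie in exactly two of them. The diagonals thus contribute at least
\begin{equation}\label{second}
3N\vp(\sqrt8)-p_2T-o(p_1)S.
\end{equation}

Finally, let $H$ be the number of regular points whose neighbors correspond to $K_h$. Each of them has two neighbors whose distance is within $2\ep$ of $4\sqrt{2/3}$, hence lies in $(3,3.3)$. A given pair arises from a bounded number of points. These pairs are neither bonds nor diagonals, and they contribute at least
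\begin{equation}\label{third}
c\,\vp(3.3)H.
\end{equation}

\smallskip\noindent\textbf{Step 4.} We conclude.
We have $\mathcal G(X)=E_u(X)-N\sigma(u)+P(u)(|\TT|-v_0N)$ and $P(u)>0$. Add \eqref{first}, \eqref{second}, \eqref{third} and the two estimates of Proposition \ref{far}, and bound the volume term by Proposition \ref{kepler}. For large $s$ we obtain
\begin{equation}\label{sum}
\mathcal G(X)\ge\sum_b\psi(t_b)+cp_1S+c\,\vp(3.3)H-C(\Theta+\|w\|)D,
\end{equation}
where, with $\bar t=\min(t,\eta)$,
\[
\psi(t)=\vp(2+t)-\vp(2)-(p-p_1)\Big(t+\frac{t^2}4\Big)+p\,\bar t-\frac{C_0p}{\sqrt2}\,\bar t^{\,2}.
\]

We claim that $\psi(t)\ge cp_1t^2$ on $[-\eta,0.4]$. For $|t|\le\eta$ and $s\ge2/\eta$, steepness gives
\[
|\vp'(2+t)-\vp'(2)|\ge p_1\big|1-(1+t/2)^{-s}\big|\ge p_1\min\Big(\frac{s|t|}4,\frac12\Big)\ge\frac{p_1|t|}{2\eta}.
\]
Since $\vp'$ is increasing, $\vp(2+t)-\vp(2)+p_1t\ge p_1t^2/(4\eta)$. The linear terms of $\psi$ add up to exactly $p_1t$. Hence, by \eqref{scales} and the choice of $\eta$,
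\[
\psi(t)\ge\Big(\frac1{4\eta}-C_0-1\Big)p_1t^2\ge p_1t^2.
\]
For $\eta<t\le0.4$ we simply have $\psi(t)\ge\frac34p\eta-o(p_1)\ge\frac12p_1\eta$. This proves the claim.

It remains to control $D$. Let $x$ be a regular point whose neighbors correspond to $K_c$. By Lemma \ref{cells}(c), each cell $Z\ni x$ is within $Ct(Z)$ of the image of the corresponding tile under an orientation-preserving isometry. If two cells $Z,Z'$ share a face, their isometries differ near $x$ by $O(t(Z)+t(Z'))$. The fourteen cells at $x$ are connected through faces, so $\tau(x)\le C\sum_{Z\ni x}t(Z)$. At all other points we use $\tau\le1$. Therefore
\[
D\le C\Big(\sum_bt_b^2+S+H\Big).
\]
Since $p_1\ge\vp(3.3)$, inequality \eqref{sum} now gives
\[
\mathcal G(X)\ge\big(c\,\vp(3.3)-C\Theta-C\|w\|\big)D.
\]
By \eqref{scales2}, the proposition follows with $c_0$ small and $s_0$ large.\qed

\subsection{Proof of Theorem \ref{th1}}

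Inequality \eqref{main} is the case $w=0$. If $X$ has density $1/v_0$ and $E_\vp(X)=N\sigma(\vp)$, then $D(X)=0$. So $X$ is a packing in which every point is surrounded by $K_c$, and it is congruent to $\Lambda$.\qed

\subsection{Proof of Theorem \ref{th2}}

We use an Ewald splitting whose long-range part has compact Fourier support, as the potentials in \cite{Su} do. Let $\chi$ be smooth, radial and supported in the unit ball, with $0\le\chi\le1$ and $\chi=1$ near $0$. Let $h$ be the bounded smooth function with Fourier transform $4\pi\chi(k)/|k|^2$, and let $w_0(|x|)=1/|x|-h(x)$. The Fourier transform of $w_0$ is $4\pi(1-\chi)/|k|^2$. This is a smooth symbol vanishing near $0$. So $w_0$ has integral zero and decays rapidly with all its derivatives. In particular $\|w_0\|<\infty$.

Let $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\ZZ\}$. Splitting the Fourier series of $G$ accordingly gives
\[
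W(X)=E_{w_0}(X)-\frac N2h(0)+\frac{2\pi}{|\TT|}\sum_{k\in\Gamma^*\setminus0}\frac{\chi(k)}{|k|^2}\Big|\sum_{j=1}^Ne^{ik\cdot x_j}\Big|^2.
\]
The last term is nonnegative. It vanishes for $X=\Lambda$, since the nonzero vectors of $\Lambda^*$ have length at least $\pi\sqrt{3/2}>1$. We conclude as above, applying Proposition \ref{general} with $w=qw_0$ and taking $q_0=c_0/\|w_0\|$.\qed

\section{The study of finite systems and ground states}\label{sec5}

Constants may now depend on $\vp$ and $\Omega$. For disjoint sets we write $I(A,A')=\sum_{x\in A,\,y\in A'}u(|x-y|)$.

We use the following surface estimate. Suppose that $A\cup A'$ has mutual distances at least $1.9$, that $A$ lies within distance $3$ of $L\Omega$, and that $A'$ lies outside the interior of $L\Omega$. Then
\begin{equation}\label{surface}
|I(A,A')|\le CL^2.
\end{equation}
Indeed $|u(r)|\le Cr^{-5}$, so a point of $A$ at distance $d$ from the boundary contributes $O((1+d)^{-2})$. At most $C(1+d)L^2$ points of $A$ are within distance $d$ of the boundary. Summing over dyadic values of $d$ gives \eqref{surface}.

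\subsection{Proof of Theorem \ref{th3}}

We prove \eqref{cont} for every $u=\vp+w$ as in Proposition \ref{general}, with $\mu=\mu(u)$ and $P=P(u)$. Step 2 of the proof of that proposition applies to finite sets. We may thus assume that $X$ has mutual distances at least $2-\eta$.

Let $\Lambda'=\{\xi\in\Lambda:\dist(\xi,L\Omega)<3\}$ and $\Lambda''=\Lambda\setminus\Lambda'$. For a large integer $k$, let $X_k$ be obtained from $\Lambda$ by replacing $\Lambda'+\gamma$ with $X+\gamma$ for every $\gamma\in k\Lambda$. The points of $X$ have the same neighbors in $X_k$ as in $X$, so $D(X_k)\ge D(X)$. Since $\mathcal G(\Lambda)=0$,
\[
\lim_{k\to\infty}\mathcal G(X_k)=\big[E_u(X)+I(X,\Lambda'')-\mu\#X\big]-\big[E_u(\Lambda')+I(\Lambda',\Lambda'')-\mu\#\Lambda'\big].
\]
Both interaction terms are $O(L^2)$. Moreover $E_u(\Lambda')=\sigma(u)\#\Lambda'-\frac12I(\Lambda',\Lambda'')$ and $v_0\#\Lambda'=|L\Omega|+O(L^2)$. The second bracket is therefore $-P|L\Omega|+O(L^2)$, and Proposition \ref{general} gives \eqref{cont}.

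Now let $u=\vp$ and $|L\Omega|=v_0N$. For $N$ points, \eqref{cont} reads
\[
E_\vp(X)\ge N\sigma+c_0\vp(3.3)D(X)-CN^{2/3}.
\]
Conversely, for a suitable $C$, the lattice $(1-CN^{-1/3})\Lambda$ has at least $N$ points in $L\Omega$. Any $N$ of them have energy at most $N\sigma+O(N^{2/3})$. This proves the theorem.\qed

\subsection{Proof of Theorem \ref{th4}}

Removing a single point shows that $\vp(|x-y|)\le\mu$ for all pairs of $X$. By \eqref{scales} and \eqref{scales2}, the mutual distances are at least $2-\eta$. We may then assume that $R\ge3$, and that $B$ is centered at $0$.

Let $A=X\cap B$. Replacing $A$ by $\Lambda\cap B_{R-2}$, and using $\vp\ge0$ and \eqref{surface}, we get
\begin{equation}\label{upper}
E_\vp(A)-\mu\#A+P|B|\le CR^2.
\end{equation}
With \eqref{cont}, this gives $D(A)\le CR^2$. All but $O(R^2)$ points of $A$ have the same neighbors in $A$ as in $X$, so the first estimate follows.

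Next, fix a smooth $w$ supported in $(1.5,2.4)$, with $w(2)=0$, $w'(2)\ne0$ and $\|w\|\le c_0\vp(3.3)$. Then $\sigma(w)=0$ and $\mu(w)=v_0P(w)\ne0$. We apply \eqref{cont} to $\vp+w$ and to $\vp-w$, and subtract \eqref{upper}. This gives
\[
\big|E_w(A)+P(w)(|B|-v_0\#A)\big|\le CR^2.
\]
Since $w(2)=0$, we have $|w(|x-y|)|\le C\tau(x)$ for every bond. By the Cauchy--Schwarz inequality and the first estimate, $|E_w(A)|\le CR^{5/2}$. The bound on $\#A$ follows. The bound on $E_\vp(A)$ then follows from \eqref{cont}, \eqref{upper} and $\mu=\sigma+v_0P$.\qed

\appendix
\section{The local inequality of Hales and Ferguson}

We explain how Proposition \ref{hales} is read from \cite[Sections 1 and 3--5]{H}. The unabridged proof is in \cite{HF}, with corrections in \cite{Rev}. We use this original local inequality, rather than the different one in \cite{DSP}, because its equality case is part of the published statement.

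The family $\mathcal Q$ is the $Q$-system, which consists of quasi-regular tetrahedra and strict quarters. The number $A(\Delta,v)$ is the weight denoted there by $A_1$. These weights are bounded and cancel over the four vertices of each simplex. This is (i).

The score of the decomposition star at $v$ is
\[
\frac{16\pi}3-4\delta_{\rm oct}\Big(|\Vor(v)|+\sum_{\Delta\ni v}A(\Delta,v)\Big),
\]
where $\delta_{\rm oct}$ is the fraction of a regular octahedron of edge $2$ covered by the unit balls at its vertices. The main theorems of \cite{H} state that the score is continuous on the compact space of decomposition stars, that its maximum is $8\,pt=16\pi/3-4\delta_{\rm oct}v_0$, and that at a maximum the vertices within distance $2.51$ of the center form $K_c$ or $K_h$. This gives (ii), and (iii) follows by compactness.

To check (iv), we recall the definition of the weights. Let $\mathrm{sol}(\Delta,v)$ be the solid angle at $v$. Let $|\Delta_v|$ be the volume of the part of $\Delta$ closest to $v$, continued analytically when the circumcenter leaves $\Delta$. The Voronoi score and the compression are
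\[
\mathrm{vor}(\Delta,v)=4\Big(\frac{\mathrm{sol}(\Delta,v)}3-\delta_{\rm oct}|\Delta_v|\Big),\qquad
\mathrm{cmp}(\Delta)=\frac14\sum_{v\in\Delta}\mathrm{vor}(\Delta,v).
\]
Then $4\delta_{\rm oct}A(\Delta,v)=\mathrm{vor}(\Delta,v)-\mathrm{sc}(\Delta,v)$, where the score $\mathrm{sc}(\Delta,v)$ is given by one of finitely many expressions, depending on the context. It may be $\mathrm{cmp}(\Delta)$ or $\mathrm{vor}(\Delta,v)$. If $v$ and $\hat v$ are the ends of an edge longer than $2.51$, it may also be the average of such a quantity over $v$ and $\hat v$, possibly increased by $\frac12(\mathrm{vor}_0(\Delta,v)-\mathrm{vor}_0(\Delta,\hat v))$. Here $\mathrm{vor}_0$ is the Voronoi score truncated at radius $1.255$.

All these expressions are Lipschitz functions of the edge lengths near the two tetrahedra in (iv). It thus suffices to see that each of them gives $A=0$ there. For the regular tetrahedron, $\mathrm{vor}=\mathrm{cmp}$ by symmetry. The other tetrahedron is a quarter of the regular octahedron. At each end of the long edge, both $|\Delta_v|$ and the solid angle are one quarter of their values for the octahedron. At the other two vertices, both are one half. By the definition of $\delta_{\rm oct}$, we get $\mathrm{vor}=0$ at all four vertices, and $\mathrm{cmp}=0$. Finally, the two values of $\mathrm{vor}_0$ agree by symmetry. This proves (iv).

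\end{document}
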